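\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\hc}{hc}
\DeclareMathOperator{\ch}{ch}
\def\ZZ{\mathbb Z}\def\CC{\mathbb C}\def\FF{\mathbb F}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cS{\mathcal S}\def\cZ{\mathcal Z}
\def\bD{\mathbf D}\def\bH{\mathbf H}\def\bV{\mathbf V}
\def\tU{\widetilde{\mathcal U}}
\def\ot{\otimes}\def\bs{\backslash}

\begin{document}

\title{Morita equivalence for Hecke categories\\ with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

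\begin{abstract}
Let $G$ be a connected reductive group and $N$ a maximal unipotent subgroup. The categorical highest weight theorem says that sheaves on $G$ under convolution are Morita equivalent to sheaves on $N\bs G/N$. It is known for coefficients of characteristic zero, where the skyscraper at the identity is a summand of the Springer sheaf. We prove it for all coefficients: for \'etale sheaves in any characteristic over any $\ZZ_\ell$-algebra, and for sheaves on a complex group over any commutative ring spectrum. In particular, the Drinfeld center of the Hecke category is always the category of sheaves on $G/G$.

The splitting of the Springer sheaf is replaced by a nilpotence theorem: the obstruction to splitting has a vanishing convolution power. We show that this persists equivariantly for a Borel subgroup, and that it persists equivariantly for $G$ exactly when the torsion index of $G$ is invertible. This determines the coefficient rings for which the horocycle transform generates all sheaves on $G/G$ in finitely many steps.
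\end{abstract}

\maketitle

\section{Introduction}

Our subject is a categorical version of an elementary question about finite groups. Let $\Gamma$ be a finite group, $U$ a subgroup, and $e\in\CC[\Gamma]$ the idempotent that averages over $U$. The $U$-invariants of a representation of $\Gamma$ form a module for the Hecke algebra $e\CC[\Gamma]e=\CC[U\bs\Gamma/U]$. Taking invariants is a Morita equivalence precisely when $e$ generates $\CC[\Gamma]$ as a two-sided ideal. For a finite reductive group and a maximal unipotent subgroup this fails in general, because there are cuspidal representations.

If functions are replaced by sheaves with coefficients of characteristic zero, and representations by module categories, then the cuspidal representations disappear. We will show that they disappear for every choice of coefficients.

\subsection{Statements of Morita equivalence and nilpotence}

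Let $k$ be an algebraically closed field. By a variety we mean a separated scheme of finite type over $k$. We write $D(X)$ for the stable $\infty$-category of sheaves on a variety $X$ with coefficients in $\Lambda$, in one of two senses.
\begin{itemize}
\item[(B)] Here $k=\CC$, $\Lambda$ is a commutative ring or a commutative ring spectrum, and $D(X)$ consists of all sheaves of $\Lambda$-modules on $X(\CC)$.
\item[(E)] Here $\ell$ is a prime invertible in $k$, $\Lambda$ is a commutative $\ZZ_\ell$-algebra, and $D(X)$ consists of $\Lambda$-modules in ind-constructible $\ZZ_\ell$-sheaves.
\end{itemize}
See \cite{Vo} and \cite[Section 10]{Zhu} for the six operations. We trivialize Tate twists. Sheaves on a quotient stack are defined by descent, and we also write $D_K(X)$ for $D(X/K)$.

Module categories will be taken in a symmetric monoidal $\infty$-category $\bV$ in which the K\"unneth formula holds. In case (B), $\bV$ consists of $\Lambda$-linear stable presentable $\infty$-categories. In case (E), it is the category $\mathrm{AGCat}$ of \cite{GRV1}, whose definition is recalled in Section~\ref{s:morita}. A variety $X$ defines an object $\bD(X)$ of $\bV$, which in case (B) is just $D(X)$.

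Fix a connected reductive group $G$ over $k$ and a Borel subgroup $B=TN$. Let $\Phi$ be the root system, $W$ the Weyl group, $\cB=G/B$ the flag variety, and $d=\dim\cB$. Convolution $\cF*\cG=m_!(\cF\boxtimes\cG)$ makes $\bD(G)$ an algebra whose unit is the skyscraper $\delta$ at the identity. Its modules in $\bV$ are called \emph{$G$-categories}. The invariants $V^N$ of a $G$-category form a module for the Hecke category $\bH=\bD(N\bs G/N)$.

The following theorem is due to Ben-Zvi, Gunningham and Orem for $\mathcal D$-modules \cite[Theorem 1.1]{BGO}, and to Gaitsgory, Rozenblyum and Varshavsky for $\overline{\mathbb Q}_\ell$-sheaves \cite[Theorem 5.2.4]{GRV2}.

\begin{theorem}[\cite{BGO,GRV2}]\label{t:known}
For $\mathcal D$-modules and for $\overline{\mathbb Q}_\ell$-sheaves, taking $N$-invariants is an equivalence from $G$-categories to modules over the Hecke category.
\end{theorem}

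The coefficients enter through the Springer sheaf. Let $N_x$ be the unipotent radical of the stabilizer of $x\in\cB$, and consider
$$
\cB\xleftarrow{\ s\ }\tU=\{(x,u): u\in N_x\}\xrightarrow{\ \mu\ }G,
\qquad \cS=\mu_!s^!\Lambda .
$$
The Gysin map of the unit section $z:\cB\to\tU$ gives a morphism
$$
\eta:\delta\longrightarrow \delta\ot R\Gamma(\cB,\Lambda)=\mu_!z_!z^!s^!\Lambda\longrightarrow\cS .
$$
In characteristic zero $\eta$ is split, and this is the geometric input to \cite{BGO}. Over any field, $\Hom(\delta,\cS)$ and $\Hom(\cS,\delta)$ are lines, and the pairing between them is the self-intersection number $\pm|W|$ of the unit section. So $\delta$ is not a summand of $\cS$ when the characteristic of $\Lambda$ divides $|W|$. To our knowledge the highest weight theorem has been open in that case, and hence also for integral coefficients.

\begin{theorem}\label{t:morita}
In cases {\rm(B)} and {\rm(E)}, with no restriction on $\Lambda$ or $G$, taking invariants is an equivalence
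$$
(-)^N:\Mod(\bD(G))\xrightarrow{\ \sim\ }\Mod(\bD(N\bs G/N)).
$$
\end{theorem}

The obstruction to splitting $\eta$ is the first map in the fiber sequence
$$
I\xrightarrow{\ \phi\ }\delta\xrightarrow{\ \eta\ }\cS .
$$
We write $\phi^n:I^n\to\delta$ for its $n$-th convolution power. All of these objects and maps are equivariant for conjugation.

Recall that the \emph{torsion index} $t(G)$ is the least positive integer of the form $\int_\cB a$, where $a$ is an integral polynomial of degree $d$ in the first Chern classes of $G$-equivariant line bundles. It divides $|W|$, and it equals $1$ for $GL_n$, $SL_n$ and $Sp_{2n}$.

\begin{theorem}\label{t:nil}\leavevmode
\begin{enumerate}
\item For every $\Lambda$, the map $\phi^{n}$ vanishes in $D(G)$ as soon as $n>\dim[G,G]$.
\item There is an integer $n=n(\Phi)$, depending only on the root system, such that for every ordinary ring $\Lambda$ we have
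$$
\phi^n=0\ \text{ in }D_B(G),\qquad t(G)\,\phi^n=0\ \text{ in }D_G(G).
$$
\item For an ordinary ring $\Lambda$, some power of $\phi$ vanishes in $D_G(G)$ if and only if $t(G)$ is invertible in $\Lambda$.
\end{enumerate}
\end{theorem}

As in \cite{BFN,BGO,GRV2}, the Barr--Beck theorem reduces the Morita equivalence to a conservativity statement. We deduce that statement from part (1). The principle that nilpotence can substitute for a splitting in descent arguments is familiar from Mathew's theory of descendable algebras \cite{Ma}.

The closest earlier result for modular coefficients is due to Eteve \cite{E}. He observed that $\delta$ is still a perverse subsheaf of $\cS$, and proved that the horocycle transform is conservative on bounded below sheaves on the twisted adjoint quotient. A general $G$-category has no $t$-structure, and we must detect equivalences between categories as well as the vanishing of objects. Part (1) allows both. Its proof combines Eteve's observation with Artin vanishing for the powers $I^n$.

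That proof relies on finite cohomological dimension, and so says nothing about equivariant sheaves. For part (2) we compare the Springer sheaf of $G$ with those of all its reductive subgroups of maximal rank, and then run an induction on Koszul complexes. Arguments of this kind, and the role of elementary abelian subgroups in part (3), go back to Quillen \cite{Q}; see also \cite{MNN}.

\subsection{Applications}

We begin with Drinfeld centers. For an algebra $\cA$ in $\bV$, let $\cZ(\cA)$ be the $\infty$-category of endomorphisms of $\cA$ as a bimodule. In characteristic zero, centers of Hecke categories were identified with character sheaves in \cite{BN,BFO}, and with all equivariant constructible sheaves in \cite{BITV}.

\begin{cor}\label{c:center}
For every $\Lambda$ there is an equivalence $\cZ(\bH)\simeq D(G/G)$.
\end{cor}

\begin{proof}
The center of $\cA$ is the category of $\bV$-linear endomorphisms of the identity functor of $\Mod(\cA)$. The equivalence of Theorem~\ref{t:morita} is $\bV$-linear, so $\cZ(\bH)\simeq\cZ(\bD(G))$. By the bar resolution, the latter is the totalization of the categories
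$$
\Hom(\bD(G)^{\ot n},\bD(G))=D(G^n\times G).
$$
After the substitution $(g_1,\dots,g_n,h)\mapsto(g_1,\dots,g_n,h(g_1\cdots g_n)^{-1})$, the structure maps are the pullbacks along the nerve of the conjugation action.
\end{proof}

Next let $\sigma$ be an endomorphism of $G$, and let $G$ act on itself by $g\cdot x=gx\sigma(g)^{-1}$. The horocycle correspondence
$$
G/_\sigma G\xleftarrow{\ \pi\ }G/_\sigma B\xrightarrow{\ q\ }(N\bs G)/_\sigma B
$$
defines adjoint functors $\hc=q_!\pi^*$ and $\ch=\pi_*q^!$. An \emph{extension of $n$ objects} will mean an object with a filtration having those $n$ graded pieces.

\begin{cor}\label{c:hc}
For every $\Lambda$, the functor $\hc$ is conservative on the whole unbounded category $D(G/_\sigma G)$. If $\Lambda$ is an ordinary ring, then moreover:
\begin{enumerate}
\item The images of $\ch$ and of $\pi_*$ generate the same thick subcategory.
\item If $t(G)$ is invertible, every $\cF\in D(G/_\sigma G)$ is a retract of an extension of $n(\Phi)$ objects $\ch(\cG_j)$. The $\cG_j$ can be taken constructible if $\cF$ is.
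\item If $\sigma$ is the identity and $t(G)$ is not invertible, then $\delta$ lies outside the thick subcategory generated by the image of $\ch$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $e\in D_B(G)$ be the dualizing sheaf of $N$. Then $q^!q_!\simeq e*(-)$, and $\cS$ is the pushforward of $e$ to $G/G$. The projection formula gives the identity $\ch\hc(\cF)\simeq\cS*\cF$ of \cite{MV}.

If $\hc(\cF)=0$, then $\phi*\cF$ is invertible, and hence so is every $\phi^n*\cF$. By Theorem~\ref{t:nil}(1), the sheaf on $G$ underlying $\cF$ is zero.

If $\phi^n*\cF=0$, then Lemma~\ref{l:order}(1) below exhibits $\cF$ as a retract of an extension of the $n$ objects $\ch\hc(I^j*\cF)$. Take $n=n(\Phi)$. By Theorem~\ref{t:nil}(2) this applies to every $\cF$ when $t(G)$ is invertible. It always applies to $\cF=\pi_*\cG$, because $\phi^n*\pi_*\cG\simeq\pi_*(\phi^n*\cG)$ and the latter convolution is $B$-equivariant. This proves (1) and (2). Part (3) follows from Proposition~\ref{p:torsion}.
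\end{proof}

When $\sigma=F$ is a Frobenius endomorphism, sheaves on $G/_FG$ are representations of the finite group $G^F$. Bonnaf\'e and Rouquier \cite{BR} proved that the cohomology complexes of Deligne--Lusztig varieties generate its perfect complexes. Bonnaf\'e, Dat and Rouquier \cite[Theorem 1.2]{BDR} proved that Deligne--Lusztig induction from tori generates the bounded derived category exactly when all elementary abelian $\ell$-subgroups of $G^F$ lie in tori. Corollary~\ref{c:hc} gives the counterpart of their criterion for sheaves on $G/G$. It also bounds the number of steps in their theorem, away from the torsion primes, independently of $\ell$ and of the finite field.

\begin{cor}
Suppose $k=\overline\FF_p$, $F$ is a Frobenius endomorphism, and $\ell\nmid p\,t(G)$. Let $\Lambda$ be a finite field of characteristic $\ell$ or the ring of integers of a finite extension of $\mathbb Q_\ell$. Then every object of $D^b(\Lambda G^F)$ is a retract of an extension of $n(\Phi)\,|W|$ complexes obtained by Deligne--Lusztig induction from $F$-stable maximal tori.
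\end{cor}

\begin{proof}
Choose $B$ and $T$ stable under $F$. The stack $(N\bs G)/_FB$ has $|W|$ Bruhat strata, so each $\cG_j$ is an extension of $|W|$ sheaves extended by zero from strata. The stratum of $w$ is the classifying stack of an extension of $T^{wF}$ by a connected unipotent group. Lang's theorem identifies its preimage in $G/_FB\simeq G^F\bs\cB$ with $G^F\bs X_w$, where $X_w$ is the Deligne--Lusztig variety. On this stratum $\ch$ sends a complex of $\Lambda T^{wF}$-modules, up to shift, to the compactly supported cohomology of the associated complex of local systems on $X_w$. This is Deligne--Lusztig induction.
\end{proof}

\begin{remark}
Theorem~\ref{t:nil}(1) is not a formal consequence of the six operations. The same definitions make sense for sheaves of vector spaces on the Lie group $SL_2(\mathbb R)$. There the singular support of any $\cS*\cF$, translated to the identity, consists of covectors that annihilate some nonzero nilpotent element \cite[Section 5.4]{KS}. This excludes the elliptic covectors, which do occur in the singular support of $\delta$. So no power of $\phi$ vanishes.
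\end{remark}

\section{Morita equivalence via the horocycle transform}\label{s:morita}

In this section we prove Theorem~\ref{t:morita}. We use Theorem~\ref{t:nil}(1) and Lemma~\ref{l:order}, which are proved independently in Section~\ref{s:nil}.

Let $\mathrm{Corr}$ be the category of correspondences of varieties, and $\mathrm{St}$ that of stable presentable $\infty$-categories. The operations $f^*$, $f_!$ and $\boxtimes$ make $D$ a commutative algebra in $\Fun(\mathrm{Corr},\mathrm{St})$ for Day convolution. In case (E), $\bV$ is the category of modules over this algebra \cite{GRV1}. An object $V$ thus has a value $V(S)$ on each variety $S$, and $\bD(X)$ is the object $S\mapsto D(X\times S)$. In case (B), we put $V(S)=D(S)\ot_\Lambda V$. In both cases
$$
\bD(X)\ot\bD(Y)\simeq\bD(X\times Y),\qquad (\bD(X)\ot V)(S)\simeq V(X\times S),
$$
and a morphism in $\bV$ is an equivalence if it is one on all values.

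Let $V$ be a $G$-category. A kernel $K\in D(X\times G\times Y)$ is a morphism $\bD(X)\to\bD(Y)\ot\bD(G)$. Together with the action, it gives functors
$$
V(X\times S)\longrightarrow V(Y\times S).
$$
This construction is exact in $K$, takes convolution of kernels to composition, and commutes with morphisms of $G$-categories. We need two consequences.

First, the category $D(X\times G)$, with convolution along the fibers over $X$, acts on $V(X\times S)$. Second, the usual adjunctions $(j_!,j^*)$ for an open embedding $j$, and $(p^*,p_!)$ for a proper map $p:X\to\mathrm{pt}$, hold for the values of $V$. Indeed, their units and counits are maps of kernels. For the same reason, these adjunctions are respected by morphisms of $G$-categories.

Let $e\in D(G)$ be the dualizing sheaf of $N$, with its Gysin map $\delta\to e$. Since $N$ is an affine space, the trace map $e*e\to e$ is invertible, and it is inverse to both maps $e\to e*e$. So $e*(-)$ is a localization functor on each $V(S)$ by \cite[Proposition 5.2.7.4]{HTT}. The local objects form the invariants $V^N$, which are a retract of $V$ in $\bV$.

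Using right convolution instead, we obtain a retract
$$
P=\bD(G)*e\simeq\bD(G/N)
$$
of the free left module $\bD(G)$. The internal Hom from $P$ to $V$ is $V^N$. The Hecke category $\bH=e*\bD(G)*e$ is the algebra of endomorphisms of $P$, acting on the right.

\begin{prop}\label{p:bb}
Suppose that $(-)^N:\Mod(\bD(G))\to\bV$ is conservative. Then it induces a $\bV$-linear equivalence $\Mod(\bD(G))\simeq\Mod(\bH)$.
\end{prop}

\begin{proof}
The functor $(-)^N$ is right adjoint to $P\ot(-)$. Since $P$ is a retract of the free module, $(-)^N$ is a retract of the forgetful functor. It therefore preserves colimits and commutes with tensoring by objects of $\bV$. With conservativity, these are the hypotheses of the Barr--Beck theorem for module categories \cite[Proposition 4.8.5.8]{HA}.
\end{proof}

We will verify conservativity by two applications of the following lemma.

\begin{lemma}\label{l:glue}
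Let $f:\cC\to\cC'$ be an exact functor between idempotent complete stable $\infty$-categories. Suppose given exact functors $u_i:\cC_i\to\cC$ and $u_i':\cC'_i\to\cC'$, and equivalences $f_i:\cC_i\to\cC'_i$ with $fu_i\simeq u'_if_i$. Assume that:
\begin{enumerate}
\item the $u_i$ and $u_i'$ all have right adjoints, or all have left adjoints, and the Beck--Chevalley maps for these adjoints are invertible;
\item the images of the $u_i$ generate $\cC$ as a thick subcategory, and those of the $u_i'$ generate $\cC'$.
\end{enumerate}
Then $f$ is an equivalence.
\end{lemma}

\begin{proof}
Passing to opposite categories if necessary, we may assume that the adjoints are right adjoints. By adjunction, $f$ is an equivalence on mapping spectra out of any object $u_i(a)$. By (2) it is fully faithful. Its essential image is then thick and contains the images of the $u'_i$.
\end{proof}

\subsection{Invariants in families}

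Regard $\tU$ as a subgroup scheme of $\cB\times G$ over $\cB$, and let $E\in D(\cB\times G)$ be its relative dualizing sheaf $s^!\Lambda$. Like $e$, it is idempotent, now for fiberwise convolution. For an open subset $O\subset\cB$, it defines a localization functor on $V(O\times S)$. We write $V(O\times S)^E$ for the full subcategory of local objects.

\begin{prop}\label{p:family}
Let $f:V\to V'$ be a morphism of $G$-categories that is an equivalence on $N$-invariants. Then for every $S$ it induces an equivalence
$$
V(\cB\times S)^E\xrightarrow{\ \sim\ }V'(\cB\times S)^E.
$$
\end{prop}

\begin{proof}
Suppose first that $G\to\cB$ has a section over $O$. The constant sheaf on its graph is invertible in $D(O\times G)$, and conjugates $\Lambda_O\boxtimes e$ to $E|_{O}$. It therefore gives an equivalence
$$
V^N(O\times S)\simeq V(O\times S)^E
$$
that commutes with $f$. So $f$ is an equivalence on $E$-local objects over any such $O$.

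Cover $\cB$ by finitely many translates of the big cell. Let $j$ run through the inclusions of these open sets and of their intersections. The functors $j_!$ and $j^*$ commute with convolution by $E$, so they restrict to adjunctions between the categories of local objects. The \v Cech resolution of the constant sheaf on $\cB$ expresses any local object $a$ as a finite colimit of the objects $j_!j^*a$. Now apply Lemma~\ref{l:glue} to the functors $j_!$.
\end{proof}

\subsection{Conservativity of invariants}

\begin{prop}\label{p:cons}
A morphism $f:V\to V'$ of $G$-categories that is an equivalence on $N$-invariants is an equivalence.
\end{prop}

\begin{proof}
Fix $S$. Since $p:\cB\to\mathrm{pt}$ is proper, there is an adjunction
$$
E*p^*(-):V(S)\rightleftarrows V(\cB\times S)^E:p_!\,,
$$
and $f$ respects it. This is the horocycle transform of $V$. The pushforward of $E$ to $G$ is $\cS$, so
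$$
p_!(E*p^*v)\simeq\cS*v .
$$

Let $n=\dim[G,G]+1$. By Theorem~\ref{t:nil}(1) and Lemma~\ref{l:order}(1), every $v\in V(S)$ is a retract of an extension of the objects $\cS*I^j*v$ for $0\le j<n$. Hence $p_!(V(\cB\times S)^E)$ generates $V(S)$ as a thick subcategory. The same holds for $V'$. Proposition~\ref{p:family} and Lemma~\ref{l:glue} show that $V(S)\to V'(S)$ is an equivalence.
\end{proof}

Theorem~\ref{t:morita} follows from Propositions~\ref{p:bb} and~\ref{p:cons}.

\section{Nilpotence and the Springer sheaf}\label{s:nil}

It remains to prove Theorem~\ref{t:nil}. We first record some formal properties of a fiber sequence $I\xrightarrow{\phi}\delta\to\cS$ in a stable monoidal $\infty$-category with unit $\delta$. For an object $v$ of a stable module category, let $o(v)$ be the least $n$ such that $\phi^n*v:I^n*v\to v$ is zero. Put $o(v)=\infty$ if there is no such $n$.

\begin{lemma}\label{l:order}\leavevmode
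\begin{enumerate}
\item If $o(v)\le n$, then $v$ is a retract of an extension of the objects $\cS*I^j*v$ for $0\le j<n$.
\item If $\phi^b*v$ factors through an object $w$, then $o(v)\le b+o(w)$.
\item For a fiber sequence $v'\to v\to v''$, we have $o(v)\le o(v')+o(v'')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $\phi^n*v$ is the composite of the maps $\phi*I^j*v$, whose cofibers are the stated objects. Since it is zero, $v$ is a retract of its cofiber.

(2) Write $\phi^b*v=hg$ with $g:I^b*v\to w$. By naturality,
$$
\phi^{a+b}*v=h\circ g\circ(\phi^a*I^b*v)=h\circ(\phi^a*w)\circ(I^a*g).
$$
This vanishes for $a=o(w)$.

(3) Let $b=o(v'')$. The composite of $\phi^b*v$ with $v\to v''$ vanishes by naturality. So $\phi^b*v$ factors through $v'$, and (2) applies.
\end{proof}

The formation of $\phi^n$ commutes with extension of scalars. It therefore suffices to prove each vanishing statement over the initial coefficient ring allowed.

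\subsection{Nilpotence via Artin vanishing}

Let $i:\{1\}\to G$ be the inclusion, and let $K_n=i^*I^n$.

\begin{prop}\label{p:artin}
For $\Lambda=\FF_\ell$, the complex $K_n$ lies in cohomological degrees at least $n-\dim[G,G]$.
\end{prop}

\begin{proof}
The $G$-orbit in $\cB\times\cB$ indexed by $w$ has dimension $d+l(w)$, and the fibers of $\tU\times_G\tU$ over it have dimension $d-l(w)$. Hence $\mu$ is semismall. It is also proper, and $\tU$ is smooth of dimension $2d$, so $\cS=\mu_*\Lambda[2d]$ is perverse.

Since $\mu^{-1}(1)=z(\cB)$, base change gives
$$
\Hom(\delta,\cS)=H^0(\cB,z^!s^!\Lambda)=H^0(\cB,\Lambda),
$$
and $\eta$ corresponds to $1$. Thus $\eta$ is a nonzero map out of a simple perverse sheaf. It follows that $I=Q[-1]$ with $Q$ perverse.

The external power $Q^{\boxtimes n}$ is perverse because $\Lambda$ is a field. The multiplication $G^n\to G$ is affine, and $!$-pushforward along an affine map is left $t$-exact for the perverse $t$-structure \cite[Corollaire 4.1.2]{BBD}. So $I^n$ lies in perverse degrees at least $n$. It is supported on $[G,G]$, and a perverse sheaf on $[G,G]$ has no stalk cohomology in degrees below $-\dim[G,G]$.
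\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nil}(1)]
We may take $\Lambda$ to be the sphere spectrum in case (B), and $\ZZ_\ell$ in case (E). The $\Lambda$-module $K_n$ is perfect. Indeed, it is built by finitely many cones from the stalks at $1$ of convolution powers of $\cS$. Each such stalk is the compactly supported cohomology of a variety with coefficients in a local system of invertible modules.

By adjunction,
$$
\Hom(I^n,\delta)=\Hom(K_n,\Lambda)=\pi_0(K_n^\vee).
$$
Let $n>\dim[G,G]$. By Proposition~\ref{p:artin}, the homotopy groups of $K_n^\vee\ot_\Lambda\FF_\ell$ lie in positive degrees, for every quotient field $\FF_\ell$ of $\pi_0\Lambda$. If $K_n^\vee\neq0$, its lowest nonzero homotopy group is finitely generated over $\pi_0\Lambda$, and so is nonzero modulo one of these primes $\ell$. That group therefore lies in positive degree. Hence $\Hom(I^n,\delta)=0$.
\end{proof}

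\subsection{Nilpotence for Borel-equivariant sheaves}

In this subsection $\Lambda$ is $\ZZ$ in case (B) and $\ZZ_\ell$ in case (E). Conjugation by $T$ factors through the adjoint torus $\bar T$, whose character lattice has the simple roots $\alpha_1,\dots,\alpha_r$ as a basis. We identify characters with their first Chern classes, so that
$$
H^*_{\bar T}(\mathrm{pt})=\Lambda[\alpha_1,\dots,\alpha_r].
$$
Convolution on $D_{\bar T}(G)$ is bilinear over this ring.

Call $\Psi\subset\Phi$ a \emph{subsystem} if $\Psi=\Phi\cap\ZZ\Psi$. A subsystem is the root system of a connected reductive subgroup $H\subset G$ containing $T$, namely the identity component of the centralizer of the subgroup scheme $\bigcap_{\alpha\in\Psi}\ker\alpha$ of $T$. The positive roots in $\Psi$ determine a Borel subgroup $B_H=TN_H\subset B$. We regard $\cS_H$, $\eta_H$ and $\phi_H$ as living on $G$, by the monoidal functor of pushforward along $H\to G$. Set
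$$
\epsilon_\Psi=\prod_{\beta\in\Phi^+\setminus\Psi}\beta,\qquad c=|\Phi^+\setminus\Psi|.
$$

\begin{prop}\label{p:sub}
There is a morphism $\rho:\cS\to\cS_H[2c]$ in $D_{\bar T}(G)$ with $\rho\circ\eta=\epsilon_\Psi\,\eta_H$. Consequently $\epsilon_\Psi^{\,n}\phi^n$ factors through $\phi_H^n[2cn]$ for every $n$.
\end{prop}

\begin{proof}
Let $\rho$ be pullback along the equivariant map over $G$
$$
\kappa:\tU_H=H\times^{B_H}N_H\longrightarrow G\times^BN=\tU .
$$
Graded morphisms from $\delta$ to $\mu_*\Lambda$ are equivariant cohomology classes on $\tU$ supported on the unit section. In these terms $\eta$ is the Thom class $\tau$ of the unit section, and $\rho\circ\eta$ is $\kappa^*\tau$. By the Thom isomorphism,
$$
\kappa^*\tau=\gamma\cdot\tau_H\quad\text{for a unique }\gamma\in H^{2c}_{\bar T}(H/B_H).
$$
We must show that $\gamma=\epsilon_\Psi$. The module $H^*_{\bar T}(H/B_H)$ is free over $H^*_{\bar T}(\mathrm{pt})$, so by localization it suffices to check this at the fixed points. These are indexed by the Weyl group $W_H$.

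Over the point $w\in W_H$, the map $\kappa$ is the inclusion ${}^wN_H\subset{}^wN$. Writing both groups as products of root subgroups identifies it equivariantly with an inclusion of linear representations. The quotient has weights $w\beta$ for $\beta\in\Phi^+\setminus\Psi$. Hence $\gamma$ restricts at $w$ to $w(\epsilon_\Psi)$. Now $w$ multiplies both $\prod_{\beta\in\Phi^+}\beta$ and $\prod_{\beta\in\Psi\cap\Phi^+}\beta$ by $\det(w)$, so it fixes their ratio $\epsilon_\Psi$. This proves the first claim.

It follows that $\eta_H[2c]\circ(\epsilon_\Psi\phi)=\rho\circ\eta\circ\phi=0$. So $\epsilon_\Psi\phi$ factors through $\phi_H[2c]$, and we take convolution powers.
\end{proof}

\begin{prop}\label{p:torus}
There is an integer $n(\Phi)$, depending only on $\Phi$, such that $\phi^{n(\Phi)}=0$ in $D_{\bar T}(G)$.
\end{prop}

\begin{proof}
We argue by induction on $|\Phi|$. If $\Phi$ is empty, then $I=0$ and we take $n(\Phi)=1$.

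Otherwise, let $b$ be the maximum of $n(\Psi)$ over the proper subsystems $\Psi$. The torus $\bar T$ acts on the corresponding subgroup $H$ through the adjoint torus of $H$, so $\phi_H^b=0$ in $D_{\bar T}(G)$. By Proposition~\ref{p:sub}, the map $\phi^b$ is annihilated by the ideal
$$
\mathfrak a=(\epsilon_\Psi^{\,b}:\Psi\subsetneq\Phi)\subset\ZZ[\alpha_1,\dots,\alpha_r].
$$
For a prime ideal $\mathfrak p$ of this polynomial ring, $\Psi=\Phi\cap\mathfrak p$ is a subsystem and $\epsilon_\Psi\notin\mathfrak p$. If $\mathfrak p$ contains $\mathfrak a$, this forces $\Psi=\Phi$. Thus every root lies in the radical of $\mathfrak a$. We obtain an integer $a$, depending only on $\Phi$, with
\begin{equation}\label{e:kill}
\alpha_j^a\,\phi^b=0\qquad(1\le j\le r).
\end{equation}

For a homogeneous class $x$, let $\fib(x)\in D_{\bar T}(\mathrm{pt})$ be the fiber of $x:\Lambda\to\Lambda[\deg x]$. Consider the Koszul objects
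$$
v_j=\delta\ot\fib(\alpha_1)\ot\cdots\ot\fib(\alpha_j)\in D_{\bar T}(G),\qquad 0\le j\le r.
$$
Let $y:G\to G/\bar T$ be the quotient map. The compactly supported cohomology of $\mathbb G_m$, with $\bar T$ acting through $\alpha_j$, is a shift of $\fib(\alpha_j)$. Since the $\alpha_j$ identify $\bar T$ with $\mathbb G_m^r$, the object $v_r$ is a shift of $\delta\ot y_!\Lambda$. By the projection formula, $\phi^n*v_r$ is a shift of $y_!y^*\phi^n$. Theorem~\ref{t:nil}(1) gives
$$
o(v_r)\le\dim[G,G]+1,
$$
and this number depends only on $\Phi$.

By \eqref{e:kill}, the map $\phi^b*v_{j-1}$ factors through $v_{j-1}\ot\fib(\alpha_j^a)$. This object is an extension of $a$ shifts of $v_j$. Parts (2) and (3) of Lemma~\ref{l:order} give
$$
o(v_{j-1})\le b+a\cdot o(v_j).
$$
Descending from $j=r$ to $j=1$ bounds $o(v_0)=o(\delta)$ in terms of $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nil}(2)]
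Let $n=n(\Phi)$. By Proposition~\ref{p:torus}, $\phi^n$ vanishes in $D_T(G)$. Since $B/T$ is an affine space, the forgetful functor $D_B(G)\to D_T(G)$ is fully faithful. So $\phi^n$ vanishes in $D_B(G)$.

Let $\pi$ be the map from the adjoint quotient of $G$ by $B$ to the adjoint quotient by $G$. It is smooth and proper with fiber $\cB$. Choose a polynomial $a$ in the characters of $B$ with $\int_\cB a=t(G)$. The composite
$$
\Lambda\longrightarrow\pi_*\Lambda\xrightarrow{\ a\ }\pi_*\Lambda[2d]\longrightarrow\Lambda,
$$
whose last map is the trace, is multiplication by $t(G)$. Hence $t(G)\phi^n$ factors through $\phi^n\ot\pi_*\Lambda\simeq\pi_*\pi^*\phi^n=0$.
\end{proof}

\subsection{The obstruction at torsion primes}

We use one classical fact. If a prime $\ell$ divides $t(G)$ and is invertible in $k$, then $G(k)$ contains an elementary abelian $\ell$-subgroup that lies in no torus. Indeed, the primes dividing $t(G)$ are the torsion primes of the root datum \cite{De}, and Steinberg \cite[\S2]{St} characterizes the torsion primes invertible in $k$ by the existence of such a subgroup.

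\begin{prop}\label{p:torsion}
Let $\Lambda$ be an ordinary ring in which $t(G)$ is not invertible. Then $\delta$ is not in the thick subcategory generated by the image of $\pi_*:D_B(G)\to D_G(G)$.
\end{prop}

\begin{proof}
Choose a quotient field $\FF$ of $\Lambda$ whose characteristic $\ell$ divides $t(G)$. In both cases (B) and (E), $\ell$ is invertible in $k$. Let $A$ be an elementary abelian $\ell$-subgroup contained in no torus. A finite $\ell$-subgroup of a Borel subgroup lies in a torus, so $A$ has no fixed point on $\cB$.

Let $\theta\in H^*(A,\Lambda)$ be the product of the classes $c_1(\chi)$ over all nontrivial characters $\chi$ of $A$. The Chern classes of a basis of characters generate a polynomial subring of $H^*(A,\FF)$, in which $\theta$ is a product of nonzero linear forms. So $\theta$ is not nilpotent.

On the other hand, $\theta$ becomes nilpotent in $H^*_A(\cB,\Lambda)$. To see this, stratify $\cB$ by stabilizers. On the stratum $Z$ with stabilizer $A'\neq A$, choose a nontrivial character $\chi$ of $A/A'$. Then $c_1(\chi)$ is pulled back from the quotient variety of $Z$ by the free action of $A/A'$, and so is nilpotent. A class that is nilpotent on each of finitely many strata is nilpotent.

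Now take the stalk at $1\in G$ and restrict the equivariance to $A$. By proper base change, an object in the image of $\pi_*$ goes to the cohomology of an $A$-equivariant sheaf on $\cB$. So $\theta$ acts nilpotently on it. The objects of $D_A(\mathrm{pt})$ on which $\theta$ acts nilpotently form a thick subcategory, and this subcategory does not contain the stalk $\Lambda$ of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nil}(3)]
If $t(G)$ is invertible, apply part (2). Conversely, suppose that $\phi^n=0$ in $D_G(G)$. By Lemma~\ref{l:order}(1), $\delta$ is a retract of an extension of the objects $\cS*I^j\simeq\pi_*(e*\pi^*I^j)$. By Proposition~\ref{p:torsion}, $t(G)$ is invertible in $\Lambda$.
\end{proof}

\end{document}
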